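\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rad}{\operatorname{rad}}

\title{\sc Restriction lower bounds and Nodal Intersections for all toral eigenfunctions against a Hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bourgain and Rudnick conjectured that the $L^2$ norm of a high-energy toral eigenfunction on a fixed curved hypersurface is bounded below by a constant times its norm on the torus. They proved this in dimensions two and three. We prove it in every dimension $d\ge4$ for all hypersurfaces outside a set of infinite codimension: almost every cubic perturbation of any given graph satisfies the bound. No eigenfunction and no subsequence of eigenvalues is discarded. For the same hypersurfaces we show that the nodal set of every high-energy eigenfunction meets the hypersurface, and we bound the measure of the intersection from below. In dimension three we obtain the lower bound $m^{1/12-\epsilon}$ for the nodal intersection length of every eigenfunction of eigenvalue $4\pi^2m$ against every curved analytic surface. Previously this intersection was only known to be non-empty.
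\end{abstract}

\section{Introduction}

Let $\T^d=\R^d/\Z^d$ with $d\ge3$, and write $e(t)=e^{2\pi it}$. For a positive integer $m$ put
$$
\lambda=\sqrt m,\qquad \cE=\cE_m=\{\mu\in\Z^d:|\mu|^2=m\},\qquad N=|\cE|.
$$
It is classical that
\begin{equation}\label{N}
N\ll_\epsilon\lambda^{d-2+\epsilon}.
\end{equation}
The Laplace eigenfunctions of eigenvalue $4\pi^2m$ are the trigonometric polynomials
$$
G(x)=\sum_{\mu\in\cE}c_\mu e(\mu\cdot x),\qquad \|G\|_2^2=\sum_{\mu\in\cE}|c_\mu|^2 .
$$
We always assume $G\ne0$, and regard $G$ as a periodic function on $\R^d$.

\subsection{Nodal intersections}

A \emph{piece} of a smooth hypersurface is a non-empty, relatively compact open subset of it. A piece $\Sigma$ is \emph{curved} if its Gauss--Kronecker curvature vanishes nowhere. For real $G$, the size of the nodal intersection against $\Sigma$ is
$$
\cL(G)=h_{d-2}\big(G^{-1}(0)\cap\Sigma\big),
$$
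where $h_{d-2}$ is Hausdorff measure. The first obstacle to estimating $\cL(G)$ for an individual eigenfunction is that $G$ might be very small on all of $\Sigma$. The following is the lower bound in \cite[Conjecture 1.9]{BR12}.

\begin{conjecture}[Bourgain--Rudnick]\label{conj}
If $\Sigma$ is real-analytic and curved, then $\|G\|_{L^2(\Sigma)}\ge c_\Sigma\|G\|_2$ for all $m\ge m_\Sigma$ and all eigenfunctions $G$, with $c_\Sigma>0$.
\end{conjecture}

Some curvature is necessary, as the functions $\sin(2\pi kx_1)$ show.

\subsubsection{Prior work}

For a random eigenfunction on $\T^3$, Maffucci \cite{Maf19} computed the mean and variance of $\cL$, and Maffucci and Rossi \cite{MR21} studied its limiting laws. In particular, along $m\not\equiv0,4,7\pmod 8$, a typical eigenfunction has $\cL\sim\pi|\Sigma|\sqrt{m/3}$. The present paper asks what remains true for \emph{every} eigenfunction.

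The known answers are due to Bourgain and Rudnick. Let $\Sigma$ be analytic and curved, and let $m$ be large. In every dimension, $G$ does not vanish identically on $\Sigma$ \cite{BR11}, and $\cL(G)\ll\sqrt m$ \cite{BR12}. In dimensions two and three, Conjecture \ref{conj} holds and the nodal set meets $\Sigma$ \cite{BR12}. In dimension two there are also lower bounds for the number of intersections, including one in terms of restriction norms \cite{BR15}.

For $d\ge4$ there has been recent progress on the companion \emph{upper} restriction bound, by Zhang and Zhu \cite{ZZ26} and by Demeter \cite{Dem26}. To our knowledge, Conjecture \ref{conj} had not been verified for any hypersurface with $d\ge4$, and no growing lower bound for $\cL(G)$ was known for $d=3$.

\subsection{Statement of the main results}

Lower bounds pass from a piece to any hypersurface containing it, so it is enough to consider graphs. Let $\cP_D$ be the space of real polynomials of degree at most $D$ on $\R^{d-1}$.

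\begin{theorem}\label{th1}
Let $d\ge4$ and $D\ge3$, and let $f$ be a smooth real function on an open set $U\subset\R^{d-1}$. There is a set $\mathcal X\subset\cP_D$ of Hausdorff dimension at most
$$
\dim\cP_D-\max\Big\{1,\Big\lfloor\frac{D+1}2\Big\rfloor-d\Big\}
$$
with the following property. Let $P\notin\mathcal X$, and let $\Sigma$ be any curved piece of the graph of $f+P$. Then for all $m\ge m_\Sigma$ and all eigenfunctions $G$,
\begin{equation}\label{main1}
\|G\|_{L^2(\Sigma)}\gg_\Sigma\|G\|_2 .
\end{equation}
If $G$ is real, it changes sign on $\Sigma$, and for $2<p\le\infty$
\begin{equation}\label{main2}
\cL(G)\gg_{\Sigma,p}\sqrt m\left(\frac{\|G\|_2}{\|G\|_{L^p(\Sigma)}}\right)^{2p/(p-2)} .
\end{equation}
\end{theorem}

With $D=3$, Conjecture \ref{conj} holds for almost every cubic perturbation of any graph, and in particular for the curved pieces of the graph of almost every cubic polynomial. So the conclusion is prevalent in the sense of \cite{HSY92}, among smooth and among analytic graphs. Letting $D\to\infty$ shows that counterexamples, if there are any, have infinite codimension.

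Since the piece is arbitrary, the nodal sets become dense in $\Sigma$ as $m\to\infty$. For analytic $\Sigma$, the bound \eqref{main2} gives the exact order $\cL(G)\asymp\sqrt m$ along any sequence with $\|G\|_{L^p(\Sigma)}\ll\|G\|_2$ for some $p>2$.

In dimension three no perturbation is needed.

\begin{theorem}\label{th2}
Let $d=3$ and let $\Sigma$ be real-analytic and curved. For all $m\ge m_\Sigma$, every real eigenfunction satisfies \eqref{main2}, and
$$
\cL(G)\gg_{\Sigma,\epsilon}m^{1/12-\epsilon}\qquad\text{for every }\epsilon>0 .
$$
\end{theorem}

\subsection{Future directions}

We do not prove that $\mathcal X$ is empty. Conjecture \ref{conj} remains open for a prescribed hypersurface, such as a round sphere in $\T^4$. The exponent in Theorem \ref{th2} is surely not optimal, and we expect $\cL(G)\gg\sqrt m$. By \eqref{main2} this would follow from a uniform $L^p$ restriction bound for a single $p>2$. Bourgain's conjectured estimate $\|G\|_{L^6(\T^3)}\ll m^\epsilon\|G\|_2$ \cite{Bou93} would give the exponent $1/4$.

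\section{Outline of the paper}

\subsection{On the proofs of the main results}

Two plane waves interact on $\Sigma$ when their directions are close, or when they are mirror images in a tangent hyperplane. Interactions of the first kind can be handled by the clustering of lattice points. Those of the second kind form a matrix of size about $N$ with entries of size $\lambda^{-(d-1)/2}$, whose norm must be shown to tend to zero. This matrix corresponds to the reflection term in quantum ergodic restriction theorems \cite{TZ13,DZ13}. The bound by absolute values is borderline for $d=3$ and loses a power of $\lambda$ for $d\ge4$.

We do not estimate this matrix directly. We cut $\Sigma$ into small patches and multiply the matrices attached to $\ell$ patches in general position, somewhat in the spirit of \cite{BG11}. On average over $P$ the product has square-root cancellation: its squared Hilbert--Schmidt norm is $O(N\lambda^{-\ell+\epsilon})$. This is summable over $m$ once $\ell\ge d+1$. A deterministic estimate bounds the norm of each factor by the measure of its patch, so the patches in special position are negligible.

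For the nodal intersections, we note that a function with few sign changes has almost non-negative autocorrelation. We show that this forces the limiting autocorrelation to solve the Helmholtz equation, which is incompatible with non-negativity.

\subsection{Non-reflecting hypersurfaces}

Let $\cS$ be the unit sphere of $\R^d$ and put $\tilde\mu=\mu/\lambda$. For $A\subset\cS$ let $\cE_A=\{\mu\in\cE:\tilde\mu\in A\}$. Given a graph $\Sigma=\sigma(U)$, where $\sigma(x)=(x,f(x))$, and $\chi\in C_c^\infty(U)$, define
$$
I_\chi(v)=\int\chi(x)e(v\cdot\sigma(x))\,dx,\qquad
M_{A,B}(\chi)=\big(I_\chi(\mu-\mu')\big)_{\mu\in\cE_A,\ \mu'\in\cE_B}.
$$
For matrices, $\|\cdot\|$ is the $\ell^2$ operator norm.

\begin{definition}
A curved graph is \textbf{non-reflecting} if $\|M_{A,B}(\chi)\|\to0$ as $m\to\infty$, for all $\chi\in C_c^\infty(U)$ and all disjoint closed sets $A,B\subset\cS$.
\end{definition}

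\begin{proposition}\label{generic}
In the setting of Theorem \ref{th1} there is a set $\mathcal X$, with the stated dimension bound, such that for $P\notin\mathcal X$ every curved piece of the graph of $f+P$ is non-reflecting.
\end{proposition}

\begin{proposition}\label{three}
If $d=3$, every curved real-analytic graph is non-reflecting.
\end{proposition}

Proposition \ref{generic} is proved in Section \ref{secarith}. Proposition \ref{three} is a reformulation of an estimate from \cite{BR12}; see \S\ref{secthree}.

\subsection{Lower bounds and sign changes}

Write $u=G\circ\sigma$, and let $w^\pm$ denote the positive and negative parts of a real function $w$.

\begin{proposition}\label{lower}
Let $\Sigma$ be non-reflecting, and let $0\le\chi\in C_c^\infty(U)$ be non-zero and supported in the interior of a closed ball $K\subset U$. For all large $m$ and all eigenfunctions with $\|G\|_2=1$,
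\begin{equation}\label{L2}
\int_K|u|^2\,dx\gg1 .
\end{equation}
If $G$ is real, then $w=\chi u$ satisfies
\begin{equation}\label{J}
\cJ:=\iint_{\R^{d-1}\times\R^{d-1}}\frac{w^+(x)\,w^-(x+y/\lambda)}{(1+|y|)^{d+1}}\,dx\,dy\gg1 .
\end{equation}
\end{proposition}

Proposition \ref{lower} is proved in Section \ref{seclimit}.

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{th1} assuming Propositions \ref{generic} and \ref{lower}]
We show that the conclusions hold for any non-reflecting $\Sigma$. Let $\|G\|_2=1$. The bound \eqref{main1} follows from \eqref{L2}, and the sign change from \eqref{J}.

Let $E_y$ be the set of $x\in K$ with $x+y/\lambda\in K$ and $u(x)u(x+y/\lambda)<0$. If a line parallel to $y$ contains $z$ zeros of $u$ in $K$, it meets $E_y$ in length at most $z|y|/\lambda$. By Eilenberg's inequality \cite[2.10.25]{Fed69}, the integral of $z$ over these lines is $O(\cL(G))$. Hence $|E_y|\ll\cL(G)|y|/\lambda$. H\"older's inequality in \eqref{J} now gives
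$$
1\ll\|u\|_{L^p(K)}^2\int\frac{|E_y|^{1-2/p}}{(1+|y|)^{d+1}}\,dy
\ll\|u\|_{L^p(K)}^2\Big(\frac{\cL(G)}\lambda\Big)^{1-2/p},
$$
which is \eqref{main2}.
\end{proof}

We record a crude restriction bound. The one-dimensional Bernstein--Nikolskii inequality, applied in the last variable, gives for compact $K\subset U$ and $1\le p<\infty$
\begin{equation}\label{bern}
\|u\|_{L^p(K)}^p\ll\lambda\,\|G\|_{L^p(\T^d)}^p .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th2} assuming Propositions \ref{three} and \ref{lower}]
After permuting coordinates, replace $\Sigma$ by a relatively compact piece of a graph contained in it. The previous proof gives \eqref{main2}.

Mudgal \cite{Mud22}, building on Benatar and Maffucci \cite{BM19}, proved the following for $d=3$. For every $X\subset\cE$, the equation $\mu_1+\mu_2+\mu_3=\mu_4+\mu_5+\mu_6$ has $O_\epsilon(m^\epsilon|X|^{11/3})$ solutions in $X$. Splitting the coefficients of $G$ dyadically by size, we get $\|G\|_{L^6(\T^3)}^6\ll\lambda^{2/3+\epsilon}\|G\|_2^6$. By \eqref{bern}, $\|G\|_{L^6(\Sigma)}^6\ll\lambda^{5/3+\epsilon}\|G\|_2^6$. So \eqref{main2} with $p=6$ yields $\cL(G)\gg\lambda^{1/6-\epsilon}$.
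\end{proof}

\section{Nearby frequencies}\label{secnear}

\subsection{Transversality}

In this section $\Sigma=\sigma(U)$ is curved, that is, $\det\nabla^2f\ne0$ on $U$. The Gauss map is then a local diffeomorphism, so it pulls null sets back to null sets. In particular, a given non-zero vector is tangent to $\Sigma$ only for a null set of $x$.

For $\xi=(\xi',\xi_d)\in\R^d$ let
$$
\pi_x\xi=\nabla_x(\xi\cdot\sigma(x))=\xi'+\xi_d\nabla f(x).
$$
The kernel of $\pi_x$ is the normal line at $\sigma(x)$. For $\chi$ supported in a fixed compact set, integration by parts shows that
\begin{equation}\label{ibp}
|\pi_xv|\ge c|v|\ \text{ on }\supp\chi\quad\Longrightarrow\quad
|I_\chi(v)|\ll_c\|\chi\|_{C^{d+1}}(1+|v|)^{-d-1}.
\end{equation}

Call a closed set $A\subset\cS$ \emph{transversal} to a compact set $K\subset U$ if, for some $c>0$,
$$
A-A\subset\Gamma:=\{v\in\R^d:|\pi_xv|\ge c|v|\text{ for all }x\in K\}.
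$$
This property survives a slight enlargement of $K$. If $\xi\in\cS$ is not tangent at $x$, then $\pi_x$ is injective on $\xi^\perp$. Hence small neighbourhoods of $\xi$ and $x$ are transversal.

Let $A$ be transversal to $K$ and let $\supp\chi\subset K$. By \eqref{ibp},
$$
\varepsilon_\chi(R):=\sum_{v\in\Gamma\cap\Z^d,\ |v|>R}|I_\chi(v)|\longrightarrow0\qquad(R\to\infty).
$$
Suppose $G$ has its frequencies in $\cE_A$. Schur's test, applied to a smooth majorant of $1_K$, gives
\begin{equation}\label{upper}
\|u\|_{L^2(K)}\ll\|G\|_2 .
\end{equation}
If moreover the frequencies are more than $R$ apart and $\chi\ge0$, it gives
\begin{equation}\label{sep}
\int\chi|u|^2\le\Big(\int\chi+\varepsilon_\chi(R)\Big)\|G\|_2^2 .
\end{equation}

\subsection{Localisation and proof of Proposition \ref{three}}\label{secthree}

Call $(\xi,\eta,x)\in\cS\times\cS\times U$ a \emph{reflection point} if $\xi-\eta$ is a non-zero normal vector at $x$. The normal components of $\xi$ and $\eta$ are then opposite and non-zero. So neither vector is tangent, and also $\xi_d\ne\eta_d$.

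Fix a countable neighbourhood basis of $\cS$ consisting of closed caps. A \emph{regular triple} $(A,B,K)$ consists of two caps from this basis and a closed ball $K\subset U$, such that $A$ and $B$ are both transversal to $K$, and $\xi_d\ne\eta_d$ for all $\xi\in A$, $\eta\in B$. Every reflection point has a neighbourhood $A\times B\times K$ of this kind.

\begin{lemma}\label{local}
For disjoint closed sets $A,B\subset\cS$ and $\chi$ supported in a fixed compact set, $\|M_{A,B}(\chi)\|\ll\|\chi\|_{C^{d+1}}$ uniformly in $m$.

Suppose each reflection point has a neighbourhood $A\times B\times K$ such that $\|M_{A,B}(\chi)\|\to0$ for all real $\chi$ supported in the interior of $K$. Then $\Sigma$ is non-reflecting.
\end{lemma}

\begin{proof}
Passing to a submatrix does not increase the norm. By compactness and a partition of unity, we may therefore work in a small neighbourhood of a point $(\xi,\eta,x)$ with $\xi\ne\eta$. If this is not a reflection point, \eqref{ibp} bounds the norm by $O(N\lambda^{-d-1}\|\chi\|_{C^{d+1}})$. If it is, Cauchy--Schwarz and \eqref{upper} bound the norm by $O(\|\chi\|_\infty)$. Both assertions follow.
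\end{proof}

\begin{proof}[Proof of Proposition \ref{three}]
Take a sufficiently small neighbourhood $A\times B\times K$ of a reflection point. For $v\in\lambda(A-B)$, stationary phase gives
$$
I_\chi(v)=\lambda^{-1}\alpha(v/\lambda)\,e(\psi(v))+O(\lambda^{-2}).
$$
Here $\alpha$ is smooth, and $\psi(v)$ is the critical value of $v\cdot\sigma$, that is, the support function of $\Sigma$. The error contributes $O(N\lambda^{-2})$ to the norm.

We may take $A$ and $B$ to be caps of equal radius, at distance at least ten times that radius. Then \cite[Lemma 1.7]{BR12} states that, for some $\delta>0$,
$$
\Big|\sum_{\mu\in\cE_A}\sum_{\mu'\in\cE_B}c_\mu\overline{c_{\mu'}}\,e(\psi(\mu-\mu'))\Big|\ll\lambda^{1-\delta}\sum_{\mu\in\cE}|c_\mu|^2 .
$$
Expanding $\alpha$ in an absolutely convergent Fourier series separates the variables in $\alpha(\tilde\mu-\tilde\mu')$. Hence $\|M_{A,B}(\chi)\|\to0$, and Lemma \ref{local} applies.
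\end{proof}

\subsection{Clusters}

Call a finite set $X\subset\Z^d$ \emph{spherical} if it lies on a sphere. Let $\dim X$ be the dimension of its affine hull. Let $\rad X$ be the radius of the unique sphere in that hull containing $X$, with $\rad X=0$ for a point. The \emph{$R$-clusters} of $X$ are the components of the graph joining points at distance at most $R$.

The next lemma goes back to Connes \cite{Con76}; a proof is in Appendix \ref{app}.

\begin{lemma}\label{cluster}
For each $R$ there is $C(R)$ such that, if a spherical set $X$ has an $R$-cluster of dimension $\dim X$, then $\rad X\le C(R)$.
\end{lemma}

We use it in inductions on dimension, of the kind familiar from the study of observability and quantum limits on tori \cite{Jaf90,Jak97,AM14}.

\begin{lemma}\label{caplower}
Let $\chi\ge0$ be non-zero and let $A$ be transversal to $\supp\chi$. For large $m$, every $G$ with frequencies in $\cE_A$ satisfies $\int\chi|u|^2\gg\|G\|_2^2$.
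\end{lemma}

\begin{proof}
Consider spherical sets $X$ with $X-X\subset\Gamma$. Let $\kappa(X)\ge0$ be the least eigenvalue of $(I_\chi(\mu-\mu'))_{\mu,\mu'\in X}$. It is invariant under translations of $X$, and Schur's test gives
\begin{equation}\label{kappa}
\kappa(X)\ge\min\{\kappa(Y):Y\text{ an $R$-cluster of }X\}-\varepsilon_\chi(R).
\end{equation}

If $\dim X\le d-1$, then $\kappa(X)>0$. Otherwise, after translating $X$ to contain $0$, we get a non-zero trigonometric polynomial that vanishes on an open part of $\Sigma$ and is constant in some direction. That direction is not tangent at some point of this part. So the polynomial vanishes on an open subset of $\R^d$, which is impossible.

Let $\kappa_j$ be the infimum of $\kappa(X)$ over $\dim X\le j$. Then $\kappa_0=\int\chi>0$. Suppose $\kappa_{j-1}>0$, and choose $R$ with $\varepsilon_\chi(R)\le\kappa_{j-1}/2$. By Lemma \ref{cluster} and \eqref{kappa},
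\begin{equation}\label{step}
\dim X=j,\quad\rad X>C(R)\quad\Longrightarrow\quad\kappa(X)\ge\kappa_{j-1}/2 .
\end{equation}
Up to translation, only finitely many $X$ have $\rad X\le C(R)$. By induction $\kappa_j>0$ for $j\le d-1$. Finally, either $\dim\cE_A\le d-1$, or $\rad\cE_A=\lambda$ and \eqref{step} with $j=d$ applies for large $m$.
\end{proof}

\section{The arithmetic part: proof of Proposition \ref{generic}}\label{secarith}

\subsection{A deterministic bound}

In this subsection $\Sigma$ is curved, $(A,B,K)$ is a regular triple, and $\chi$ is real and supported in the interior of $K$. We first remove the lattice points that have a close neighbour.

\begin{lemma}\label{resonant}
Fix $v\in\Z^d\setminus\{0\}$. The submatrix of $M_{A,B}(\chi)$ formed by the rows $\mu$ with $\mu+v\in\cE$ has norm $o(1)$ as $m\to\infty$.
\end{lemma}

\begin{proof}
We may assume $|\chi|\le1$. The rows in question satisfy $2\mu\cdot v=-|v|^2$, so $\tilde\mu$ is within $o(1)$ of $A\cap v^\perp$. Consider the compact set
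$$
Z=\{(x,\eta)\in K\times B:\ \pi_x\eta\in\pi_x(A\cap v^\perp)\}.
$$
For fixed $\eta\in B$, the directions of the vectors $\eta-\xi$ with $\xi\in A\cap v^\perp$ form a null subset of $\cS$. Hence $\{x:(x,\eta)\in Z\}$ is null. Take smooth functions $0\le b\le1$, equal to $1$ near $Z$, that decrease to $1_Z$. By Dini's theorem, $\int_Kb(x,\eta)\,dx$ tends to zero uniformly in $\eta\in B$.

Fix $\delta>0$ and put $R_0=1$. Given $R_j$, let $C_j$ be the largest number of lattice points in a ball of radius $C(R_j)$. Choose $b_j$ as above with
$$
C_j\sup_{\eta\in B}\int_Kb_j(x,\eta)\,dx\le\delta .
$$
Consider the Gram matrix in $L^2(K)$ of the functions
$$
F_{j,\mu'}(x)=\chi(x)\,b_j(x,\tilde\mu')\,e(\mu'\cdot\sigma(x)),\qquad\mu'\in\cE_B .
$$
By \eqref{ibp} we can choose $R_{j+1}\ge R_j$, independently of $m$, so that in each row the entries indexed by points more than $R_{j+1}$ apart have absolute sum at most $\delta$.

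For each $\mu'\in\cE_B$ there is $j\in\{0,\dots,d\}$ such that its $R_j$-cluster and its $R_{j+1}$-cluster in $\cE_B$ have the same dimension. Assign $\mu'$ to a class $Y_j$ accordingly. By Lemma \ref{cluster}, a point of $Y_j$ has at most $C_j$ points of $\cE_B$ within distance $R_{j+1}$. So the Gram matrix of the $F_{j,\mu'}$ with $\mu'\in Y_j$ has norm at most $2\delta$.

In the columns $\mu'\in Y_j$, split the amplitude $\chi$ as $\chi b_j(\cdot,\tilde\mu')+\chi(1-b_j(\cdot,\tilde\mu'))$. By Cauchy--Schwarz and \eqref{upper}, the first part gives a matrix of norm $O(\sqrt\delta)$, with a constant depending only on $A$, $K$ and $\Sigma$. On the support of the second part, $|\pi_x(\tilde\mu-\tilde\mu')|$ is bounded below for large $m$. By \eqref{ibp} that part has norm $O_\delta(N\lambda^{-d-1})$. Sum over $j$, let $m\to\infty$, and then let $\delta\to0$.
\end{proof}

\begin{lemma}\label{L1}
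We have $\displaystyle\limsup_{m\to\infty}\|M_{A,B}(\chi)\|\le\int|\chi|$.
\end{lemma}

\begin{proof}
Fix $R$ and a smooth $\chi_1\ge|\chi|$ supported in $K$. Delete all rows and columns indexed by points that have another point of $\cE$ within distance $R$. By Lemma \ref{resonant}, and the same lemma with $A$ and $B$ exchanged, this changes the norm by $o(1)$. By Cauchy--Schwarz and \eqref{sep}, the remaining matrix has norm at most $\int\chi_1+\varepsilon_{\chi_1}(R)$. Let $R\to\infty$ and take the infimum over $\chi_1$.
\end{proof}

\subsection{Averaging over the perturbation}

Now $f$ is the arbitrary smooth function of Theorem \ref{th1}. We write $I_\chi(v;P)$ and $M_{A,B}(\chi;P)$ for the objects attached to $f+P$. Put
$$
\Delta=\dim\cP_D,\qquad \ell=\max\{d+1,\lfloor(D+1)/2\rfloor\}.
$$
Call $(x_1,\dots,x_\ell)$ \emph{free} if the map $P\mapsto(P(x_i),\nabla P(x_i))_{i\le\ell}$ from $\cP_D$ to $\R^{\ell d}$ is onto. The following elementary fact is proved in Appendix \ref{app}.

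\begin{lemma}\label{free}
The tuples that are not free form a closed null subset of $(\R^{d-1})^\ell$.
\end{lemma}

For $\alpha_i\in\R$ and $x_i,y_i,z_i\in\R^{d-1}$ define the linear functional
\begin{equation}\label{Lambda}
\Lambda(P)=\sum_{i=1}^\ell\Big(\alpha_iP(x_i)-z_i\cdot\int_0^1\nabla P\big(x_i+r(y_i-x_i)\big)\,dr\Big).
\end{equation}
Call a tuple of closed dyadic cubes $Q_1,\dots,Q_\ell\subset U$ \emph{admissible} if
\begin{equation}\label{adm}
\|\Lambda\|_{\cP_D^*}\gg|\alpha|+|z|\qquad\text{uniformly for }x_i,y_i\in Q_i .
\end{equation}
When $y_i=x_i$, this inequality says that the tuple is free. By continuity, all tuples of cubes lying close enough to a given free tuple are admissible.

For each dyadic cube $Q$ of side $2^{-j}$, fix a smooth function $0\le\chi_Q\le1$, supported in the interior of $Q$, with $\int\chi_Q\ge(1-2^{-j})|Q|$.

\begin{lemma}\label{average}
Let $(Q_i)$ be admissible, put $\chi_i=\chi_{Q_i}$, and let $\omega$ be a real Schwartz function on $\cP_D$. Let $v_i=(v_i',s_i)$ and $w_i=(w_i',t_i)$ be vectors in $\R^{d-1}\times\R$ with $|t_i|\gg\lambda$. Then
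$$
\Big|\int\omega(P)^2\prod_{i=1}^\ell I_{\chi_i}(v_i;P)\,\overline{I_{\chi_i}(w_i;P)}\,dP\Big|
\ll\lambda^{-\ell(d-1)}\Big(1+\sum_i|v_i-w_i|\Big)^{-\ell d-1}.
$$
\end{lemma}

\begin{proof}
Write out the integrals $I_{\chi_i}(v_i;P)$ and $I_{\chi_i}(w_i;P)$ in variables $x_i$ and $y_i$, and substitute $y_i=x_i+z_i/t_i$. The Jacobian is $O(\lambda^{-\ell(d-1)})$. With $\alpha_i=s_i-t_i$ in \eqref{Lambda}, we have
$$
\sum_i\big(s_iP(x_i)-t_iP(y_i)\big)=\Lambda(P),
$$
and likewise for $f$. Integration in $P$ produces $\Psi(\Lambda)$, where $\Psi$ is a fixed Schwartz function on $\cP_D^*$. For fixed $z$, the remaining integral is a unimodular constant times
$$
\int e\Big(\sum_i(v_i'-w_i')\cdot x_i\Big)\,e(\Lambda(f))\,\Psi(\Lambda)\prod_i\chi_i(x_i)\chi_i(x_i+z_i/t_i)\,dx .
$$

On the support, all $x$-derivatives of $\Lambda$ and of $\Lambda(f)$ are $O(|\alpha|+|z|)$. By \eqref{adm}, the function multiplying the first exponential is therefore $O_k((1+|\alpha|+|z|)^{-k})$ for every $k$, together with all its $x$-derivatives. Integration by parts bounds the integral by
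$$
O_k\big((1+|v'-w'|)^{-k}(1+|s-t|+|z|)^{-k}\big).
$$
Take $k$ large and integrate in $z$.
\end{proof}

Let $A,B$ be closed caps with $\xi_d\ne\eta_d$ on $A\times B$, and let $(Q_i)$ be admissible. Define the alternating product of $\ell$ factors
$$
W_m(P)=M_{A,B}(\chi_{Q_1};P)\,M_{B,A}(\chi_{Q_2};P)\,M_{A,B}(\chi_{Q_3};P)\cdots .
$$

\begin{lemma}\label{product}
The set of $P\in\cP_D$ for which $\|W_m(P)\|$ does not tend to zero has Hausdorff dimension at most $\Delta-(\ell-d)$.
\end{lemma}

\begin{proof}
It suffices to consider $P$ in a fixed ball. Choose a real Schwartz function $\omega$, with compactly supported Fourier transform, such that $\omega\ge1$ on that ball. The $(\mu_0,\mu_\ell)$ entry of $W_m(P)$ is
$$
\sum_{\mu_1,\dots,\mu_{\ell-1}}\ \prod_{i=1}^\ell I_{\chi_{Q_i}}(\mu_{i-1}-\mu_i;P),
$$
where the points $\mu_i$ lie alternately in $\cE_A$ and $\cE_B$. Each step $\mu_{i-1}-\mu_i$ has last coordinate of size $\gg\lambda$.

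Expand the squared Hilbert--Schmidt norm as a sum over pairs of paths with the same endpoints. There are at most $N^{\ell+1}$ choices for the first path. The second is then determined by its steps $(w_i)\in\Z^{\ell d}$, and the bound of Lemma \ref{average} is summable over these. By \eqref{N},
\begin{equation}\label{HS}
\int\omega(P)^2\|W_m(P)\|_{\rm HS}^2\,dP\ll N^{\ell+1}\lambda^{-\ell(d-1)}\ll\lambda^{d-2-\ell+\epsilon}.
\end{equation}

As a function of $P$, $\omega W_m$ has Fourier support in a ball of radius $O(\lambda)$. Tile $\cP_D$ by cubes $q$ of side $1/\lambda$. The Plancherel--P\'olya inequality, applied to each entry, gives
$$
\sum_q\sup_q\|\omega W_m\|_{\rm HS}^2\ll\lambda^\Delta\int\|\omega W_m\|_{\rm HS}^2\,dP .
$$
So for fixed $\delta>0$, the part of the ball where $\|W_m(P)\|\ge\delta$ is covered by $O(\lambda^{\Delta+d-2-\ell+\epsilon})$ such cubes. Since $\lambda=\sqrt m$, the series $\sum_m\lambda^{\Delta+d-2-\ell+\epsilon-s}$ converges for $s>\Delta+d-\ell+\epsilon$. The points covered for infinitely many $m$ therefore have $s$-dimensional Hausdorff measure zero. Let $\epsilon$ and $\delta$ tend to zero along a sequence.
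\end{proof}

\subsection{Proof of Proposition \ref{generic}}

\begin{proof}
Let $\mathcal X$ be the union of the exceptional sets in Lemma \ref{product}, over all admissible tuples and all eligible pairs of caps from our basis. The union is countable, so $\mathcal X$ satisfies the dimension bound.

Fix $P\notin\mathcal X$ and a curved piece of the graph of $f+P$. Take a regular triple $(A,B,K)$ for this piece and a real $\chi$ supported in the interior of $K$. Write $M(\cdot)=M_{A,B}(\cdot\,;P)$. By Lemma \ref{local} it suffices to prove that $\|M(\chi)\|\to0$.

Let $\chi^{(j)}=\sum_Q\chi(x_Q)\chi_Q$, where $Q$ runs over the dyadic cubes of side $2^{-j}$ contained in $K$, and $x_Q$ is the centre of $Q$. Then $\|\chi-\chi^{(j)}\|_{L^1}\to0$.

For any matrix $M$, the alternating product $MM^*M\cdots$ of $\ell$ factors has norm $\|M\|^\ell$. Apply this to $M(\chi^{(j)})$ and expand into tuples of cubes. Admissible tuples contribute $o(1)$ as $m\to\infty$, because $P\notin\mathcal X$. Lemma \ref{L1} bounds the others, so
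$$
\limsup_{m\to\infty}\|M(\chi^{(j)})\|^\ell\le\|\chi\|_\infty^\ell\sum_{(Q_i)\text{ not admissible}}|Q_1|\cdots|Q_\ell| .
$$
Given a compact set of free tuples, every product of cubes meeting it is admissible once $j$ is large. By Lemma \ref{free}, the right-hand side therefore tends to zero as $j\to\infty$. Lemma \ref{L1} also gives $\limsup_m\|M(\chi-\chi^{(j)})\|\le\|\chi-\chi^{(j)}\|_{L^1}$. Letting $j\to\infty$ completes the proof.
\end{proof}

\section{Limit measures: proof of Proposition \ref{lower}}\label{seclimit}

\subsection{Preliminaries}

Let $\Sigma$ be non-reflecting. Take any sequence of eigenfunctions with $\|G\|_2=1$ and $m\to\infty$. Passing to a subsequence, we may assume that the weak limits
$$
\tau_v=\lim\sum_\mu c_{\mu+v}\overline{c_\mu}\,\delta_{\tilde\mu},\qquad v\in\Z^d,
$$
exist, where $c_\mu=0$ for $\mu\notin\cE$. The measure $\tau=\tau_0$ is a probability measure on $\cS$. Each $\tau_v$ has total variation at most $1$ and is supported in $v^\perp$.

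For a rational subspace $V$, let $\cS_V$ be the set of $\xi\in\cS$ such that $\Z^d\cap\xi^\perp$ spans $V$. These sets form a countable partition of $\cS$, as in \cite{AM14}. Define
$$
k=\max\{\dim V:\tau(\cS_V)>0\},\qquad k'=\max\{k-1,0\}.
$$

\begin{lemma}\label{growth}
For $R\ge1$ we have $\sum_{|v|\le R}\|\tau_v\|\ll R^{k'}$, where $\|\cdot\|$ is the total variation norm. If $k=0$, then $\tau_v=0$ for all $v\ne0$.
\end{lemma}

\begin{proof}
Let $\dim V=j\ge1$, and choose $j$ coordinates onto which $V$ projects injectively. Fixing $j-1$ of them leaves a line, which meets a sphere at most twice. So each $\mu\in\cE$ has $O(R^{j-1})$ points of $\cE\cap(\mu+V)$ within distance $R$, uniformly in $V$. Since $2|c_{\mu+v}c_\mu|\le|c_{\mu+v}|^2+|c_\mu|^2$, we obtain the inequality of measures
$$
\sum_{v\in V\cap\Z^d,\ |v|\le R}|\tau_v|\ll R^{j-1}\tau .
$$
In particular, every $\tau_v$ is absolutely continuous with respect to $\tau$. On $\cS_V$ only the $\tau_v$ with $v\in V$ can be non-zero. Summing over $V$ gives both claims.
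\end{proof}

Let $\Omega=\{(x,\xi)\in U\times\cS:\xi\text{ is not tangent at }x\}$. For smooth $b$ with compact support in $U\times\cS$, put
$$
\mathcal Q_m(b)=\sum_{\mu,\mu'}c_{\mu'}\overline{c_\mu}\int b(x,\tilde\mu)\,e\big((\mu'-\mu)\cdot\sigma(x)\big)\,dx .
$$

\begin{lemma}\label{rho}
There is a positive Radon measure $\rho$ on $\Omega$ such that, for $b\in C_c^\infty(\Omega)$,
\begin{equation}\label{formula}
\lim\mathcal Q_m(b)=\int b\,d\rho=\sum_{v\in\Z^d}\iint b(x,\xi)\,e(v\cdot\sigma(x))\,dx\,d\tau_v(\xi).
\end{equation}
If $U'\subset U$ is open and non-empty, and $E\subset\cS$ is a Borel set with $\tau(E)>0$, then $\rho(\Omega\cap(U'\times E))>0$.
\end{lemma}

\begin{proof}
On a compact subset of $\Omega$ we have $|\pi_xv|\gg|v|$ for $v\perp\xi$. By \eqref{ibp}, the series in \eqref{formula} converges absolutely and is $O(\sup_\xi\|b(\cdot,\xi)\|_{C^{d+1}})$. Call its sum $\rho(b)$.

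By a partition of unity we may assume that $b$ is supported in the interior of $K\times A_0$, where the closed cap $A_0$ lies in the interior of a cap $A$ transversal to $K$. First let $b=\chi\otimes\beta$, that is, $b(x,\xi)=\chi(x)\beta(\xi)$. The terms of $\mathcal Q_m(b)$ with $\tilde\mu'\notin A$ contribute $o(1)$, since $\Sigma$ is non-reflecting. Group the others according to $v=\mu'-\mu$. By \eqref{ibp} and dominated convergence, their sum tends to $\rho(b)$.

With Lemma \ref{local}, the same splitting gives $|\mathcal Q_m(\chi\otimes\beta)|\ll\|\chi\|_{C^{d+1}}\|\beta\|_\infty$. Expanding a general $b$ in a Fourier series in $x$, we conclude that $\mathcal Q_m(b)\to\rho(b)$.

Now let $\chi\ge0$ be non-zero and let $\beta$ be real. By dominated convergence again, and by Lemma \ref{caplower},
\begin{equation}\label{pos}
\rho(\chi\otimes\beta^2)=\lim\int\chi\Big|\sum_\mu\beta(\tilde\mu)c_\mu e(\mu\cdot\sigma)\Big|^2dx\ \ge\ c_{\chi,A}\int\beta^2\,d\tau,
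\end{equation}
with $c_{\chi,A}>0$. Any $b\ge0$ is approximated, in the norm above, by sums $\sum_ib(x,\xi_i)\beta_i(\xi)^2$, where $(\beta_i^2)$ is a fine partition of unity. Hence $\rho$ is a positive measure.

For the last claim, choose $\xi$ in the support of $\tau|_E$ and $x\in U'$ with $(x,\xi)\in\Omega$. Apply \eqref{pos} near $(x,\xi)$. As $\beta$ is arbitrary, it is an inequality between measures in $\xi$, which we restrict to $E$.
\end{proof}

\begin{proof}[Proof of \eqref{L2}]
Suppose that $\|u\|_{L^2(K)}\to0$ along some sequence. Choose $\xi\in\supp\tau$ and an interior point $x$ of $K$ with $(x,\xi)\in\Omega$. Let $\chi_1,\beta\ge0$ be bump functions with small supports around $x$ and $\xi$. By Cauchy--Schwarz and \eqref{upper}, $|\mathcal Q_m(\chi_1\otimes\beta^2)|\ll\|u\|_{L^2(K)}\to0$. This contradicts \eqref{pos}.
\end{proof}

\subsection{Sign changes}

\begin{proof}[Proof of \eqref{J}]
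Suppose that $\cJ\to0$ along a sequence of real eigenfunctions, and form $\tau_v$, $k$ and $\rho$ as above. The measure $\tau$ is even.

For a real Schwartz function $\psi$ on $\R^{d-1}$, let $T_\psi$ be the Fourier multiplier with symbol $\psi(\cdot/\lambda)$. For real $\theta\in C_c^\infty(U)$ put
$$
\nu_m(\theta,\psi)=\int\theta\,w\,\overline{T_\psi w}\,dx .
$$
Write $T_\psi$ as a convolution at scale $1/\lambda$, and expand $\chi$ and $\sigma$ by Taylor's formula. This gives
$$
T_\psi\big(\chi\,e(\mu\cdot\sigma)\big)(x)=e(\mu\cdot\sigma(x))\big(\chi(x)\psi(\pi_x\tilde\mu)+\lambda^{-1}r_\mu(x)\big),
$$
where $r_\mu$ is bounded in $C^{d+1}(K)$ uniformly in $\mu$ and $m$. Cut $r_\mu$ off to a neighbourhood of $\supp\chi$, expand it in a Fourier series, and use \eqref{bern} with $p=2$. We obtain
\begin{equation}\label{symbol}
\nu_m(\theta,\psi)=\mathcal Q_m\big(\theta(x)\chi(x)^2\psi(\pi_x\xi)\big)+O\big(\lambda^{-1/2}\|w\|_{L^2}\big).
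\end{equation}

If $g\ge0$ is an even Schwartz function and $\theta\ge0$, then
\begin{equation}\label{auto}
\nu_m(\theta,\widehat g)=\iint\theta(x)g(y)\,w(x)w(x+y/\lambda)\,dx\,dy\ \ge\ -C_{\theta,g}\,\cJ=o(1).
\end{equation}
Fix such a function $g_0$ for which $\varphi=\widehat{g_0}$ is non-negative, compactly supported, and at least $1$ on the unit ball. Put $\varphi_L=\varphi(L\,\cdot)$. Taking $g(y)=L^{1-d}g_0(y/L)(1-\cos2\pi\zeta\cdot y)$ in \eqref{auto}, we find that for fixed $L$ and $\zeta$
\begin{equation}\label{peak}
\nu_m\big(\theta,\ \varphi_L(\cdot-\zeta)+\varphi_L(\cdot+\zeta)\big)\le2\nu_m(\theta,\varphi_L)+o(1).
\end{equation}
We always take $L$ so large that $\varphi_L$ is supported in the ball of radius $1/2$. A unit tangent vector $\xi$ has $|\pi_x\xi|\ge1$, so $\chi(x)^2\varphi_L(\pi_x\xi)$ belongs to $C_c^\infty(\Omega)$.

\medskip\noindent\emph{Step 1: the functions $w$ are bounded in $L^2$.}
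Fix $L$ and take $\theta=1$ on $K$. By Plancherel, $\nu_m(\theta,\psi)=\int\psi(\cdot/\lambda)|\widehat w|^2$. By \eqref{symbol} and Lemma \ref{rho}, the right-hand side of \eqref{peak} is $O(1+\lambda^{-1/2}\|w\|_{L^2})$. Integration by parts shows that $\widehat w$ has $L^2$ mass $o(1)$ outside a ball of radius $O(\lambda)$. Summing \eqref{peak} over a fixed finite set of $\zeta$ therefore gives $\|w\|_{L^2}^2\ll1+\lambda^{-1/2}\|w\|_{L^2}$, as required.

After passing to a subsequence, the $w$ have a semiclassical measure \cite[Theorem 5.2]{Zwo12}. This is a finite positive measure $\nu$ on $K\times\R^{d-1}$ with $\nu_m(\theta,\psi)\to\int\theta\otimes\psi\,d\nu$. Let $\pi(x,\xi)=(x,\pi_x\xi)$ and
$$
Z_0=\{\pi(x,\xi):x\in K,\ \xi\in\cS\text{ tangent at }x\}.
$$
This compact set is disjoint from $\pi(\Omega)$, since $\pi_x\xi$ determines the tangential component of $\xi$. By \eqref{symbol} and Lemma \ref{rho},
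\begin{equation}\label{ident}
\nu=\pi_*(\chi^2\rho)\qquad\text{on the complement of }Z_0 .
\end{equation}

\medskip\noindent\emph{Step 2: the measure $\nu$ does not charge thin sets.}
By curvature, the set of $x\in K$ with $\varphi_L(\pi_x\xi)\ne0$ has measure $O(L^{1-d})$, uniformly in $\xi\in\cS$. Indeed, on that set $|\xi_d|\gg1$ and $\nabla f(x)=-\xi'/\xi_d+O(1/L)$. For $v\perp\xi$, integration by parts then gives
$$
\Big|\int\chi(x)^2\varphi_L(\pi_x\xi)\,e(v\cdot\sigma(x))\,dx\Big|\ll L^{1-d}(1+|v|/L)^{-d-1}.
$$
By \eqref{ident}, \eqref{formula} and Lemma \ref{growth},
\begin{equation}\label{zero}
\int1\otimes\varphi_L\,d\nu\ll L^{k'+1-d}.
\end{equation}
Pass to the limit in \eqref{peak}. As $\theta\ge0$ is arbitrary, for every Borel set $E\subset K$ and every $\zeta$ we get
\begin{equation}\label{ball}
\nu\big(E\times B(\zeta,1/L)\big)\le2\int1_E\otimes\varphi_L\,d\nu .
\end{equation}

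Let $Z=\{\pi(x,\xi):x\in K,\ \xi\in C_x\}$, where $C_x$ is a great subsphere of $\cS$ of dimension $j$, depending smoothly on $x$. Partition $K$ into sets $E$ of diameter at most $1/L$. Over each of them, $Z$ is covered by $O(L^j)$ sets $E\times B(\zeta,1/L)$. By \eqref{zero} and \eqref{ball}, $\nu(Z)\ll L^{j+k'+1-d}$. Letting $L\to\infty$,
\begin{equation}\label{thin}
j+k'\le d-2\quad\Longrightarrow\quad\nu(Z)=0 .
\end{equation}

\medskip\noindent\emph{Step 3: identification of $\nu$.}
Suppose $k\ge1$, and choose $V$ of dimension $k$ with $\tau(\cS_V)>0$. Take $C_x=\cS\cap V^\perp$. Then $j=d-1-k$ and $k'=k-1$, so $\nu(Z)=0$ by \eqref{thin}. But $\nu(Z)>0$, by \eqref{ident} and the last claim of Lemma \ref{rho}.

Hence $k=0$. Now \eqref{thin} with $j=d-2$ gives $\nu(Z_0)=0$. By Lemma \ref{growth} and \eqref{formula}, $\rho=dx\otimes\tau$ on $\Omega$, and the complement of $\Omega$ is null for $dx\otimes\tau$. Therefore
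$$
\nu=\pi_*(\chi^2dx\otimes\tau).
$$

\medskip\noindent\emph{Step 4: the contradiction.}
Let $F(z)=\int e(z\cdot\xi)\,d\tau(\xi)$. This is an even real-analytic function on $\R^d$ with $F(0)=1$. In the limit, \eqref{auto} becomes
$$
\iint\theta(x)\chi(x)^2g(y)\,F\big(y,\nabla f(x)\cdot y\big)\,dx\,dy\ge0
$$
for all $\theta\ge0$ and all even $g\ge0$. So $F\ge0$ on the tangent hyperplane $\{(y,\nabla f(x)\cdot y)\}$ whenever $\chi(x)>0$. By curvature, the union of these hyperplanes contains a non-empty open cone, and hence arbitrarily large balls.

The mean of $F$ over the sphere with centre $z$ and radius $R$ equals $a(R)F(z)$, where $a(R)$ is the mean of $e(R\xi_1)$ over $\cS$. This Bessel function takes negative values, so fix $R$ with $a(R)<0$. The centres $z$ whose closed $R$-ball lies in the cone form a non-empty open set. For each of them $F(z)\ge0$ and $a(R)F(z)\ge0$, so $F(z)=0$. By analyticity $F\equiv0$, contradicting $F(0)=1$.
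\end{proof}

\appendix

\section{Proofs of technical lemmas}\label{app}

\begin{proof}[Proof of Lemma \ref{cluster}]
Let $Y$ be an $R$-cluster with $\dim Y=\dim X$, and pick $y_0\in Y$. Suppose we have chosen affinely independent points $y_0,\dots,y_j\in Y$ within distance $O_R(1)$ of $y_0$, and let $H$ be their affine hull. Up to translation there are only $O_R(1)$ such configurations, so the sphere through them in $H$ has radius $O_R(1)$. This sphere contains $X\cap H$.

If $Y\not\subset H$, connectedness gives a point $y_{j+1}\in Y\setminus H$ within distance $R$ of $Y\cap H$, and we continue. After at most $d$ steps $Y\subset H$. Then $H$ is the affine hull of $X$, and $\rad X=O_R(1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{free}]
The tuples that are not free form an algebraic set, so it suffices to exhibit one free tuple.

Suppose $2\ell-1\le D$, and take distinct points $x_1,\dots,x_\ell$. For $j\ne i$ let $L_{ij}$ be an affine function vanishing at $x_j$ but not at $x_i$. An affine function times $\prod_{j\ne i}L_{ij}^2$ can have any value and gradient at $x_i$, and it vanishes to second order at the other points. So the tuple is free.

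It remains to treat $\ell=d+1$, for which we use only cubics. Identify $\cP_3$ with the cubic forms in $X_1,\dots,X_d$. By Euler's identity, prescribing the value and gradient at $x$ amounts to prescribing the gradient of the form at $(1,x)$. After a linear change of variables and rescaling, $d+1$ vectors in general position become $e_1,\dots,e_d$ and $\mathbf 1=e_1+\dots+e_d$.

The monomials $X_i^2X_j$, including $j=i$, let us prescribe the gradients at $e_1,\dots,e_d$. The monomials $X_iX_jX_k$ with distinct indices have zero gradient at those points, and gradient $e_i+e_j+e_k$ at $\mathbf 1$. These vectors span $\R^d$ because $d\ge4$. So the gradient at $\mathbf 1$ can be prescribed as well.
\end{proof}

\end{document}
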